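# Eulerian chaos for the stochastic Navier–Stokes equations on ellipsoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional Navier–Stokes equations with additive white-in-time forcing can have a strictly positive top Lyapunov exponent at their unique stationary measure. There is no Galerkin truncation. The domain is a nearly round triaxial ellipsoid of asphericity $\delta$, and the exponent changes sign at viscosities of order $\delta^{2/3}$. The proof combines a fast-transport reduction to a stochastic rigid body with a new finite-time criterion for positivity. The criterion also holds on flat tori.

## 1. Introduction

Let $(\Sigma,g)$ be a closed connected oriented surface with Poisson bracket $\{\cdot,\cdot\}$. Let $A=-\Delta_g$ on mean-zero functions, with orthonormal eigenfunctions $e_k$ and eigenvalues $0<\mu_1\le\mu_2\le\cdots$. Consider
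$$
d\omega=\big(N(\omega)-\nu A\omega\big)\,dt+\sum_{k\ge1} b_ke_k\,d\beta_k,\qquad N(\omega)=\{A^{-1}\omega,\omega\}, \tag{1.1}
$$
where the $\beta_k$ are independent Brownian motions. On a topological sphere, or on a flat torus with mean-zero velocity, this is the vorticity form of the stochastic Navier–Stokes equations, with viscosity given by the Hodge Laplacian.

Let $J_{r,t}$ be the solution operator of the equation linearised along the stationary solution. The top Lyapunov exponent is the almost sure limit
$$\lambda=\lim_{t\to\infty}t^{-1}\log\|J_{0,t}\|_{L^2\to L^2}.$$
*Eulerian chaos* means $\lambda>0$. It is expected at high Reynolds number.

### Previous results

- Bedrossian, Blumenthal and Punshon-Smith [1] proved $\lambda>0$ for a class of finite-dimensional SDEs. Bedrossian and Punshon-Smith [2] extended this to Galerkin truncations of (1.1) on tori, with a viscosity threshold depending on the truncation.
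- For the full equation on the torus, with power-law noise on all modes, Hairer, Punshon-Smith, Rosati and Yi [7] proved $\lambda>-\infty$.
- In that setting, Lian, Liu and Lu [10] and Punshon-Smith and Rosati [12] proved unique ergodicity of the projective process and the Furstenberg–Khasminskii formula. These results do not give the sign of $\lambda$. The paper [12] calls positivity "widely open for SPDEs". It also raises the question of convergence rates for finite-time exponents.
- Hairer and Stacy [8] proved transverse instability of a degenerate stationary measure for Galerkin truncations.
- The preprint [13] constructs horseshoes for deterministically forced Navier–Stokes equations on tori. A horseshoe does not determine the exponent of the stationary measure of (1.1).

To my knowledge, no uniquely ergodic instance of (1.1) was known to have $\lambda>0$, on any domain.

### Results

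Let $M=\operatorname{diag}(m_1,m_2,m_3)$ have trace zero and distinct entries, and put $h(x)=x\cdot Mx$. Let $g_\delta$, $0\le\delta\le\delta_0$, be any smooth family of metrics on $S^2$ such that $g_0$ is the unit round metric and
$$\partial_\delta g_\delta|_{\delta=0}=h\,g_0 .$$
The triaxial ellipsoids $\sum_j(1-\delta m_j)x_j^2=1$, parametrised radially, form such a family.

Fix integers $s\ge11$ and $n_0\ge2$. We force the three lowest modes at unit strength and all the others weakly:
$$
b_1=b_2=b_3=1,\qquad \delta^{n_0}\le \mu_k^{s/2}b_k\le\delta^2\quad(k\ge4). \tag{1.2}
$$
Then (1.1) has a unique stationary measure. Set
$$R=c_0\,\delta\,\nu^{-3/2},\qquad c_0=\sqrt{3/(4\pi)}.$$

**Theorem A.** Consider (1.1)–(1.2) on $(S^2,g_\delta)$.

1. For every $\Lambda>0$ there is $R_0>0$ such that, for every $R_1>R_0$ and all sufficiently small $\delta>0$,
$$\lambda\ge\Lambda\nu>0\qquad\text{whenever }R_0\le R\le R_1 .$$
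2. There is $R_->0$ such that, for all sufficiently small $\delta>0$, we have $\lambda\le-\nu/2$ whenever $R\le R_-$.

Thus the flow on each sufficiently round ellipsoid of the family is chaotic for an interval of small viscosities. The ratio of the endpoints of this interval can be made arbitrarily large by decreasing $\delta$. I do not prove positivity on the flat torus, or for all small $\nu$ on a fixed surface.

The substitution $\omega(t)=\nu\omega'(\nu t)$ divides $\lambda$ by $\nu$ and turns (1.1) into
$$
d\omega=(N(\omega)-A\omega)\,dt+dW,\qquad W=\sum_k\sigma_ke_k\beta_k,\quad \sigma_k=\nu^{-3/2}b_k. \tag{1.3}
$$
From now on, $J$ and $\lambda$ refer to (1.3).

For a function $p$, let $V_p=\{p,\cdot\}$ be its Hamiltonian vector field. Let $S_p=\nabla V_p+(\nabla V_p)^T$ be its strain tensor, which is trace-free. Write $\|\cdot\|$ for the $L^2$ norm and $x^\pm=\max(\pm x,0)$.

**Theorem B.** Let $g$ range over a compact smooth family of metrics on $\Sigma$, and let $s\ge11$ be an integer. Suppose that, for some $L\ge2$,
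$$
L^{-1}\le\mu_k^{s/2}\sigma_k\le L\ \text{ for all }k,\qquad \|S_p\|_{L^\infty}\ge L^{-1}\|p\|\ \text{ for all mean-zero }p\in C^2. \tag{1.4}
$$
Then $\lambda>-\infty$, and for every $T\ge1$,
$$
\lambda T\le \mathbb E\log\|J_{0,T}\|\le\lambda T+\lambda^-+C\log L .
$$
The constant $C$ depends only on the family and on $s$. In particular, $\lambda>0$ if and only if $\mathbb E\log\|J_{0,T}\|>C\log L$ for some $T\ge1$.

On a flat torus, $\|S_p\|_{L^2}=\sqrt2\,\|Ap\|$. So for fixed power-law noise and $\nu\le1/2$, Theorem B applies with $\log L=O(\log(1/\nu))$. It gives an $O(1/T)$ convergence rate for the mean finite-time exponent.

### Method

We use the idea of Cerrai and Paskal [5], who build on Cerrai and Freidlin [4]. Fast transport and a spectral gap collapse an SPDE onto a finite-dimensional SDE. Finite-time estimates that are uniform in the initial state then transfer long-time exponential rates from the SDE to the SPDE. In [5] the rate is that of an exit time. Here it is the Lyapunov exponent.

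In (1.3) the fluid rotates almost rigidly at speed of order $\delta^{-1}$. The gap between the eigenvalues $2$ and $6$ of the round sphere controls the other modes, through the energy–enstrophy functional used by Marchioro [11]. The limit is a stochastic Euler top, which is chaotic by [1].

The main obstacle is that the noise is unbounded. Rare excursions invalidate the reduction, and could send the expanding direction into arbitrarily strongly damped modes. Theorem B shows that such events cannot cancel enough growth. Its proof uses Gaussian expansions, as do [7, 8]. The new point is that we perturb the solution along a loop that returns exactly to the original trajectory. This gives anti-concentration against directions that depend on the future.

## 2. Preliminaries

In Sections 2 and 3 we assume (1.4), and constants depend only on the family of metrics and on $s$.

Write $\|f\|_k=\|A^{k/2}f\|$ for the norm of the mean-zero Sobolev space $H^k$. The derivative of $N$ is
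$$B(f)w=\{A^{-1}f,w\}+\{A^{-1}w,f\}=B(w)f .$$
The form $\langle p,\{f,f'\}\rangle$ is alternating, and $[A,V_p]=-\operatorname{div}(S_p\nabla\,\cdot)$. Hence
$$
\langle p,B(A\varphi)A\chi\rangle=\langle V_p\varphi,A\chi\rangle+\langle V_p\chi,A\varphi\rangle=\int S_p(\nabla\varphi,\nabla\chi). \tag{2.1}
$$
We also have $\{f,f'\}=\operatorname{div}(f'V_f)$ and $B(f)^*p=\{p,A^{-1}f\}+A^{-1}\{f,p\}$. Sobolev multiplication therefore gives, for integers $0\le k\le s-1$,
$$
\|B(f)w\|_{k-1}+\|B(f)^*w\|_{k-1}\le C\|f\|_{\max(k,2)}\|w\|_k. \tag{2.2}
$$

Put $\Gamma_{r,t}=\exp(C\int_r^t\|\omega\|_6^2)$. Energy estimates for $w'=-Aw+B(\omega)w$ and its adjoint give, for $0\le k\le6$ and $0<t-r\le1$,
$$
\begin{gathered}
\|J_{r,t}\|_{H^k\to H^k}\le\Gamma_{r,t},\qquad
\|J_{r,t}-I\|_{H^k\to H^{k-1}}\le C\Gamma_{r,t}(t-r)^{1/2},\\
\|J_{r,t}\|_{L^2\to H^6}+\|J_{r,t}^*\|_{L^2\to H^6}\le C\Gamma_{r,t}(t-r)^{-3}.
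\end{gathered}\tag{2.3}
$$
By backward uniqueness [14, Ch. III, §6], $J_{r,t}$ is injective. We write
$$\ell(r,t)=\log\|J_{r,t}\|.$$

Pathwise well-posedness is classical. So are existence and uniqueness of the stationary measure when every mode is forced [6, 9]. The proofs use only inequalities valid on any closed surface. Our arguments apply to any ergodic stationary measure and do not use uniqueness. Let $(\omega_t)_{t\in\mathbb R}$ be the stationary solution.

For every $n<\infty$ we have the standard bounds
$$
\mathbb E\sup_{0\le t\le1}\|\omega_t\|_6^n\le L^{C_n},\qquad \mathbb E\|\omega_0\|_{s-1}^2\le L^{C}. \tag{2.4}
$$
Indeed, for $1\le k\le s-2$, interpolation gives
$$|\langle N(\omega),A^k\omega\rangle|\le C\|\omega\|_{1/2}\|\omega\|_k\|\omega\|_{k+1}\le\tfrac12\|\omega\|_{k+1}^2+C(1+\|\omega\|)^C .$$
Moreover $\langle N(\omega),\omega\rangle=0$ and $\sum\sigma_k^2\mu_k^{s-2}\le CL^2$. Itô's formula, first in $L^2$ and then in $H^{s-2}$, yields (2.4) as in [9, Ch. 2].

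## 3. The finite-time criterion

### 3.1. Four interactions connect any two directions

**Lemma 1.** Let $Y\ge L$, $\|p\|=\|w\|=1$ and $\|p\|_6,\|w\|_6\le Y$. There are $f_1,\dots,f_4$ with $\|f_i\|_{s+2}\le1$ such that
$$|\langle p,B(f_4)B(f_3)B(f_2)B(f_1)w\rangle|\ge Y^{-C}.$$

*Proof.* The two outer factors will replace $p$ and $w$ by multipoles, which form a compact family after normalisation.

*Step 1: multipoles.* Let $\mathcal G(x,y)$ be the kernel of $A^{-1}$. Let $\theta=(S,v)\ne0$ consist of a trace-free symmetric tensor and a vector at a point $y$. Define
$$\mathfrak m_\theta(x)=S:\nabla_y^2\mathcal G(x,y)+v\cdot\nabla_y\mathcal G(x,y).$$
This function is harmonic off $y$.

In an isothermal coordinate $z$, the function $\mathcal G+(2\pi)^{-1}\log|z(x)-z(y)|$ is smooth. Centring the coordinate at $y$, we get
$$\mathfrak m_\theta=\operatorname{Re}(\alpha z^{-2}+\alpha' z^{-1})+\text{smooth},\qquad(\alpha,\alpha')\neq0 .$$
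Hence $S_{\mathfrak m_\theta}\ne0$ in a punctured neighbourhood of $y$. Also $\mathfrak m_\theta$ is nonconstant and harmonic on the connected set $\Sigma\setminus\{y\}$, so its critical points are isolated.

*Step 2: the middle factors.* Let $p',\chi'$ be harmonic on a disc $O$, and let $\varphi_2,\varphi_3\in C_c^\infty(O)$. By (2.1),
$$
\langle p',B(A\varphi_3)B(A\varphi_2)A\chi'\rangle
=\int S_{p'}\big(\nabla\varphi_3,\nabla A^{-1}V_{\chi'}A\varphi_2\big)=:\Psi(p',\chi').
$$
The right side depends only on the restrictions of $p'$ and $\chi'$ to $O$.

The operator $\operatorname{div}(S_{p'}\nabla A^{-1}V_{\chi'}A\,\cdot)$ is pseudodifferential of order three. Its principal symbol at a covector $k$ is a nonzero constant times $S_{p'}(k,k)\,V_{\chi'}\cdot k$. So $\Psi(p',\chi')\neq0$ for some $\varphi_2,\varphi_3$, provided $S_{p'}$ and $\nabla\chi'$ are both nonzero at some point of $O$. By Step 1, any two multipoles admit such a disc, away from both poles.

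The set of triples $(g,\theta,\theta')$ with $|\theta|=|\theta'|=1$ is compact. By continuity, there are $c>0$ and a finite list of choices $(O,\varphi_2,\varphi_3)$ with the following property. For all $g$ and all nonzero $\theta,\theta'$, one of these choices has $O$ at distance at least $c$ from both poles and satisfies
$$
|\Psi(\mathfrak m_\theta,\mathfrak m_{\theta'})|\ge c|\theta||\theta'|. \tag{3.1}
$$

*Step 3: the outer factors.* Put $\chi=A^{-1}w$, and define
$$\theta(y)=(S_p,\operatorname{div}S_p)(y),\qquad\theta'(y)=(S_\chi,\operatorname{div}S_\chi+V_w)(y).$$
For $x\notin\operatorname{supp}\varphi$,
$$
(B(A\varphi)^*p)(x)=-\int\varphi(y)\,\mathfrak m_{\theta(y)}(x)\,dy,\qquad
(A^{-1}B(A\varphi)w)(x)=\int\varphi(y)\,\mathfrak m_{\theta'(y)}(x)\,dy. \tag{3.2}
$$
The first identity follows from (2.1) by integration by parts. For the second, put $q=\mathcal G(x,\cdot)$. By (2.1) the left side equals $\int\varphi\,[A,V_q]\chi$. On $\operatorname{supp}\varphi$ the function $Aq$ is constant, so there
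$$[A,V_q]\chi=-[A,V_\chi]q+V_wq=\operatorname{div}(S_\chi\nabla q)+V_wq .$$
This proves (3.2).

Since $1=\langle Aw,\chi\rangle$, we have $\|\chi\|\ge c/Y$. By (1.4), there are points $y_0,y_0'$ with $|\theta(y_0)||\theta'(y_0')|\ge cY^{-3}$. Choose $(O,\varphi_2,\varphi_3)$ as in (3.1) for this pair.

Since $H^6\subset C^4$, the function $(y,y')\mapsto\Psi(\mathfrak m_{\theta(y)},\mathfrak m_{\theta'(y')})$ is $CY^2$-Lipschitz on a neighbourhood of $(y_0,y_0')$ of fixed size. Take $\varphi_4,\varphi_1$ to be nonnegative bumps of mass one and radius $c'Y^{-5}$, centred at $y_0,y_0'$, with $c'$ small. By (3.2), the choice $f_i=A\varphi_i$ gives a pairing of modulus at least $cY^{-3}$. Finally $\|f_i\|_{s+2}\le Y^C$, and we normalise. ∎

### 3.2. Anti-concentration given the past and the future

**Lemma 2.** There are constants $C_0,C_1\ge1$ with the following property. Let $Y\ge L$ and $\tau=Y^{-C_0}$. Let $p,w$ be unit vectors that are Borel functions of $(\omega_t)_{t\notin(0,2\tau)}$. Then
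$$\mathbb P\big(\|p\|_6\le Y,\ \|w\|_6\le Y,\ |\langle p,J_{0,2\tau}w\rangle|\le Y^{-C_1}\big)\le C/Y .$$

*Proof.* We may assume that $Y$ is large. Define $\epsilon$ by $\epsilon^{9/2}=Y^{-C_1}$. We first choose $C_0$ large, and then $C_1$ large in terms of $C_0$.

*Step 1: a loop.* Let $f_1,\dots,f_4$ be independent centred Gaussian fields with covariance $A^{-s-2}$, independent of $(\omega,W)$. They lie in $H^s$, and their Cameron–Martin space is $H^{s+2}$. Include them in the $\sigma$-field at time $0$.

Let $a_i\ge0$ be a smooth bump of integral one supported in $((i-1)\tau/4,i\tau/4)$, with $|a_i'|\le C\tau^{-2}$. Put
$$\rho_t=\epsilon\sum_{i=1}^4a_i(t)f_i,\qquad \Phi=\rho'+A\rho+N(\omega)-N(\omega+\rho).$$
Both vanish for $t\ge\tau$.

Let $t_*$ be the first time at which $\int_0^t\|\omega\|_{s-1}^2=1$, capped at $2\tau$. Set $t_*=0$ instead if some $\|f_i\|_s>Y$. By (2.4), for $C_0$ large,
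$$\mathbb P(t_*<2\tau)\le C/Y .$$
All time norms below are taken on $[0,t_*]$. By (2.2),
$$\|\Phi\|_{L^2H^{s-2}}\le\kappa:=C\epsilon Y\tau^{-2}.$$

Let $\Pi$ project onto the modes with $\mu_k^{1/2}\le\epsilon^{-2/5}$. Let $\vartheta(t)$ equal $1$ on $[0,\tau]$ and decrease linearly to $0$ at $2\tau$. Solve
$$y'+Ay=B(\omega+\rho)y+\vartheta N(y)-(1-\Pi)\Phi,\qquad y_0=0.$$
Since $\kappa$ is small, the $H^{s-1}$ energy estimate, (2.2) and a continuity argument give a solution on $[0,t_*]$ with
$$\|y\|_{L^\infty H^{s-1}}+\|y\|_{L^2H^s}\le C\kappa .$$
The $L^2$ energy estimate and $s\ge11$ give
$$
\|y\|_{L^2H^1}\le C\|(1-\Pi)\Phi\|_{L^2H^{-1}}\le C\kappa\,\epsilon^{2(s-1)/5}\le C\kappa\epsilon^4. \tag{3.3}
$$

Define the adapted control $u=(\Pi\Phi+\vartheta'y)\mathbf 1_{[0,t_*]}$. Let $\tilde\omega$ agree with $\omega$ for $t\le0$, and solve (1.3) with $dW+u\,dt$ in place of $dW$ for $t\geq0$. Substitution shows that
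$$\tilde\omega=\omega+\rho+\vartheta y\qquad\text{on }[0,t_*].$$
On the event $\{t_*=2\tau\}$ we therefore have $\tilde\omega_t=\omega_t$ for all $t\notin(0,2\tau)$. On this event, the two paths give the same $p$ and $w$.

By (1.4), the Cameron–Martin norm of the control is at most
$$L\|u\|_{L^2H^s}\le CY(\epsilon^{-4/5}+\tau^{-1})\kappa\le Y^{-1}$$
for $C_1$ large. By Girsanov's theorem and Pinsker's inequality, the laws of the entire paths $\omega$ and $\tilde\omega$ are within $1/Y$ in total variation.

Let $\tilde J$ be the propagator along $\tilde\omega$. It now suffices to show that
$$
\mathbb P\big(t_*=2\tau,\ \|p\|_6,\|w\|_6\le Y,\ |\langle p,\tilde J_{0,2\tau}w\rangle|\le\epsilon^{9/2}\big)\le C/Y. \tag{3.4}
$$

*Step 2: expansion.* Work on the event in (3.4). The bounds (2.3) hold with $\Gamma\le C$ along $\omega$, $\omega+\rho$ and $\tilde\omega$.

We have $\|B(y)v\|\le C\|v\|_2\|y\|_1$. So by (3.3) and Duhamel's formula, replacing $\tilde\omega$ by $\omega+\rho$ changes the pairing by at most $CY\kappa\epsilon^4$.

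Next iterate Duhamel's formula in $B(\rho)$ through order four. Each factor costs one derivative, and $\int\|\rho\|_6\,dt\le C\epsilon Y$. The remainder is therefore at most $C(\epsilon Y)^5\|w\|_5$. For $C_1$ large we obtain
$$|\langle p,\tilde J_{0,2\tau}w\rangle-\mathcal P(f_1,\dots,f_4)|\le\epsilon^{9/2}.$$
Here $\mathcal P$ is a continuous polynomial of degree at most four whose coefficients depend only on $\omega$.

The part of $\mathcal P$ that is odd in each $f_i$ is the multilinear form
$$\epsilon^4\int\prod_ia_i(t_i)\,\big\langle p,J_{t_4,2\tau}B(f_4)J_{t_3,t_4}\cdots B(f_1)J_{0,t_1}w\big\rangle\,dt_1\cdots dt_4 .$$
Evaluate this form at the four vectors from Lemma 1. By (2.2) and (2.3), replacing the five propagators by the identity changes the integral by at most $CY\tau^{1/2}$. For $C_0$ large, the form thus has modulus at least $\epsilon^4Y^{-C}$ at these vectors, with $C$ independent of $C_1$.

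The $L^2$ norm of a multilinear form in independent Gaussians is its Hilbert–Schmidt norm on the Cameron–Martin spaces. Taking odd parts is an orthogonal projection. Hence
$$\mathbb E[\mathcal P^2\mid\omega]^{1/2}\ge\epsilon^4Y^{-C}.$$

The Carbery–Wright inequality [3] states that a nonzero polynomial of degree at most four in Gaussian variables satisfies
$$\mathbb P(|\mathcal P|\le\alpha\|\mathcal P\|_{L^2})\le C\alpha^{1/4}.$$
The constant is independent of the dimension, so the inequality applies here by approximation. Applied conditionally on $\omega$, it bounds the probability in (3.4) by $C(\epsilon^{1/2}Y^C)^{1/4}$. This is at most $C/Y$ for $C_1$ large. ∎

### 3.3. Reverse subadditivity

**Proposition 3.** There is $\alpha_0$ with $L^{-C}\le\alpha_0\le1/(4C_1)$ such that the following holds. If $t_0<t_1<t_2$ and $0<\alpha\le\min(\alpha_0,t_1-t_0,t_2-t_1)$, then almost surely
$$
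\ell(t_0,t_2)\ge(1+C_1)\big[\ell(t_0,t_1)+\ell(t_1,t_2)\big]-C_1\big[\ell(t_0,t_1-\alpha)+\ell(t_1+\alpha,t_2)\big]-Z, \tag{3.5}
$$
where $Z\ge0$ and $\|Z\|_{L^4(\mathbb P)}\le C\log(L/\alpha)$.

*Proof.* By stationarity take $t_1=0$. Put $\Gamma=\Gamma_{-\alpha,\alpha}$. By (2.4), we can choose $\alpha_0$ so that $\|\log\Gamma\|_{L^4(\mathbb P)}\le1$. With $C'$ large, define
$$Y_0=C'L\alpha^{-3}\Gamma^3\,\frac{\|J_{t_0,-\alpha}\|}{\|J_{t_0,0}\|}\,\frac{\|J_{\alpha,t_2}\|}{\|J_{0,t_2}\|}.$$
Each ratio is at least $\Gamma^{-1}$, so $Y_0\ge4L/\alpha$.

For each deterministic power of two $Y\ge4L/\alpha$, let $\tau=Y^{-C_0}\le\alpha/4$. From a countable dense set of unit vectors, choose the first $v$ and the first $q$ such that
$$\|J_{t_0,0}v\|\ge\tfrac12\|J_{t_0,0}\|,\qquad\|J_{2\tau,t_2}^*q\|\ge\tfrac12\|J_{2\tau,t_2}\|.$$
Let $w$ and $p$ be the normalisations of $J_{t_0,0}v$ and $J_{2\tau,t_2}^*q$. They are functions of the path outside $(0,2\tau)$. We have $\|J_{0,t_2}\|\le\Gamma\|J_{2\tau,t_2}\|$. Together with the smoothing bound in (2.3), this shows that $\|p\|_6,\|w\|_6\le Y$ whenever $Y\ge Y_0$.

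Let $Y_1$ be twice the largest of these powers of two for which the event in Lemma 2 occurs, with $Y_1=1$ if there is none. A union bound gives $\mathbb P(Y_1>x)\le C/x$.

Take a power of two $Y\in[Y_0Y_1,2Y_0Y_1]$. For this $Y$ we have $|\langle p,J_{0,2\tau}w\rangle|>Y^{-C_1}$. Therefore
$$\|J_{t_0,t_2}\|\ge|\langle q,J_{t_0,t_2}v\rangle|\ge\tfrac14Y^{-C_1}\Gamma^{-1}\|J_{t_0,0}\|\,\|J_{0,t_2}\| .$$
Taking logarithms gives (3.5) with $Z=C(\log(L/\alpha)+\log\Gamma+\log Y_1)$. ∎

**Lemma 4.** Let $T\ge1$. Let $\Theta\ge1$ be a random variable such that, for all $[r,t]\subset[0,T]$,
$$\ell(r,t)\le\Theta,\qquad\text{and}\qquad \|J_{r,t}\|\ge\tfrac12\ \text{ if }t-r\le1/\Theta .$$
Then
$$\|\ell(0,T)^-\|_{L^2(\mathbb P)}\le C\log L\;\|(T\Theta)^C\|_{L^4(\mathbb P)}.$$

*Proof.* Let $I$ be a dyadic subinterval of $[0,T]$ of generation $j$, with halves $I',I''$. Apply (3.5) with $\alpha=\min(\alpha_0,2^{-j-1})$ to get
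$$\ell(I)^-\le(1+C_1)\big(\ell(I')^-+\ell(I'')^-\big)+2C_1\Theta+Z_I,\qquad\|Z_I\|_{L^4}\le C(j+\log L).$$
Put $Z_*=\sum_j4^{-j}\sum_{I\text{ of generation }j}Z_I$. Then $\|Z_*\|_{L^4}\le C\log L$.

Let $k$ be the least integer with $2^k\ge T\Theta$. Intervals of generation $k$ have $\ell(I)^-\le\log2$, and earlier ones have $Z_I\le4^kZ_*$. Iterating $k$ times gives
$$\ell(0,T)^-\le C^{k+1}(\Theta+Z_*)\le C(T\Theta)^C(1+Z_*).$$
Hölder's inequality concludes the proof. ∎

**Proof of Theorem B.** By (2.3), Lemma 4 applies with $\Theta=CT(1+\sup_{[0,T]}\|\omega\|_6^2)$. By (2.4), $a(t)=\mathbb E\,\ell(0,t)$ is then finite for $t\ge1$. By subadditivity it is finite for all $t\ge0$. Kingman's theorem gives
$$\lambda=\lim_{t\to\infty}a(t)/t=\inf_{t>0}a(t)/t,$$
which proves the lower bound.

Choose $\alpha\in[\alpha_0/2,\alpha_0]$ with $T/\alpha$ an integer, and fix a real number $\lambda'>\lambda$. The function $\tilde a(t)=a(t)-\lambda't$ tends to $-\infty$. So it attains its maximum over $\{0,\alpha,2\alpha,\dots\}$ at some $\bar t$.

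If $\bar t=0$, the maximum is $0$. Otherwise $a(\bar t)-a(\bar t-\alpha)\ge\lambda'\alpha$. Taking expectations in (3.5) at the times $0,\bar t,2\bar t$ gives
$$\tilde a(\bar t)\ge\tilde a(2\bar t)\ge2\tilde a(\bar t)+2C_1\alpha\lambda'-C\log L .$$
In both cases,
$$a(T)\le\lambda'T+\tfrac12(\lambda')^-+C\log L .$$
With $T=1$ this bounds $\lambda'$ from below, so $\lambda>-\infty$. Now let $\lambda'\downarrow\lambda$. ∎

## 4. The fast-transport reduction

From now on we work on $(S^2,g_\delta)$ with the noise (1.2), with $0<R\le R_1$ and $\delta$ small. Constants may depend on $R_1$. For smooth functions, $O(\cdot)$ refers to every $C^k$ norm.

Let $Q$ be the orthogonal projection onto $\overline{\operatorname{span}}\{e_k:k\ge4\}$. Put $K=1-2A^{-1}$. Then
$$
N(\omega)=\tfrac12\{\omega,K\omega\}. \tag{4.1}
$$

### 4.1. Geometry

Write $[u,v,w]=u\cdot(v\times w)$. Orient the sphere so that the round bracket is $\{f,f'\}_0=[x,\nabla f,\nabla f']$.

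**Lemma 5.** Label $e_1,e_2,e_3$ and choose their signs suitably. For $a\in\mathbb R^3$ put $e(a)=c_0^{-1}\sum_{j\le3}a_je_j$.

(a) $Ke(a)=\delta e(Da)$ with $D=-\frac25M+O(\delta)$, and $\frac12\le K\le1$ on the range of $Q$.

(b) $\{e(a),e(a')\}=e(a\times a')+O(\delta|a||a'|)$, and $S_{e(a)}=O(\delta|a|)$.

(c) There is a linear map $G:\mathbb R^3\to\operatorname{Ran}Q$ with $Ga=O(|a|)$ and
$$Q\{e(a),\delta^{-1}e(Da)+Ga\}=O(\delta|a|^2).$$

(d) $\|S_p\|_{L^\infty}\ge c\delta\|p\|$ for every mean-zero $p\in C^2$.

*Proof.* Up to $O(\delta^2)$ in the coefficients, $A=(1-\delta h)A_0$ and $\{\cdot,\cdot\}=(1-\delta h)\{\cdot,\cdot\}_0$. The function $hx_j-\frac25m_jx_j$ is a spherical harmonic of degree three, with eigenvalue $12$.

The spectral projection for the three eigenvalues near $2$ is smooth in $\delta$. On its range, $(A-2)/\delta$ extends smoothly to $\delta=0$. Its limit there is $-\frac45M$, which has simple spectrum. So the three eigenpairs are smooth in $\delta$, and first-order perturbation gives
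$$
\mu_j=2-\tfrac45\delta m_j+O(\delta^2),\qquad e(a)=a\cdot x+\delta\big(\tfrac15h\,(a\cdot x)+\text{linear}\big)+O(\delta^2|a|). \tag{4.2}
$$
Also $\mu_4\to6$. Linear functions generate rotations of the round sphere, and $\{a\cdot x,a'\cdot x\}_0=[x,a,a']$. This proves (a) and (b).

For (c), take $|a|,|a'|\le C$. Write $\equiv$ for equality modulo linear functions of $x$. Cramer's rule, dotted with $x\in S^2$, gives
$$
(v\cdot x)[x,u,u']=[v,u,u']+(u\cdot x)[x,v,u']+(u'\cdot x)[x,u,v]. \tag{4.3}
$$
Using $\nabla h=2Mx$ and (4.3) with $(u,u',v)=(a,a',Mx)$, we get
$$\{h\,(a\cdot x),a'\cdot x\}_0+\{a\cdot x,h\,(a'\cdot x)\}_0\equiv4h[x,a,a'].$$
By (4.2), the order-$\delta$ coefficient of $\{e(a),e(a')\}-e(a\times a')$ is therefore $\equiv(-1+\frac45-\frac15)h[x,a,a']$. The projection $Q$ maps linear functions to $O(\delta)$. Taking $a'=Da$ gives
$$
\delta^{-1}Q\{e(a),e(Da)\}=\tfrac4{25}Q\big(h[x,a,Ma]\big)+O(\delta). \tag{4.4}
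$$

Now let $f_a=h\,(Ma\cdot x)+|Mx|^2(a\cdot x)$. Then
$$\{a\cdot x,f_a\}_0=2(Ma\cdot x)[x,a,Mx]+2(a\cdot x)[x,a,M^2x]+h[x,a,Ma].$$
Since $\operatorname{tr}M=0$, we have $[x,a,M^2x]=-[x,Ma,Mx]$. By (4.3) with $(u,u',v)=(a,Mx,Ma)$,
$$\{a\cdot x,f_a\}_0\equiv3h[x,a,Ma].$$
As $f_a$ is odd, $Qf_a\equiv f_a+O(\delta)$. Hence $Ga=-\frac4{75}Qf_a$ cancels the main term of (4.4).

For (d), the Gauss curvature is $1+O(\delta)$. Bochner's formula gives
$$\tfrac14\|S_p\|_{L^2}^2\ge\tfrac12\|Ap\|^2-(1+C\delta)\|p\|_1^2\ge\|Qp\|^2-C\delta\|p\|^2 .$$
This proves (d) if $\|Qp\|\ge\|p\|/2$. Otherwise $|\langle p,e_l\rangle|\ge\|p\|/2$ for some $l\le3$. With $\{j,k,l\}=\{1,2,3\}$, (4.2) and (b) give
$$\Big|\int S_p(\nabla e_j,\nabla e_k)\Big|=|\mu_k-\mu_j|\,|\langle p,\{e_j,e_k\}\rangle|\ge c\delta\|p\| .\qquad∎$$

### 4.2. The solution and its linearisation

Decompose the stationary solution, and any solution $w$ of the linearised equation, as
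$$\omega=\delta^{-1}e(X)+\eta,\qquad w=e(\xi)+\zeta,\qquad\eta=Q\omega,\quad\zeta=Qw .$$
Define
$$z=\langle K\zeta,\zeta\rangle^{1/2},\qquad U=1+\delta\|\omega\|,\qquad\varepsilon=\delta U^2+\delta^{-1}\|\eta\|_1^2,\qquad F(x)=-\tfrac15\,x\times Mx .$$
Then $|X|\le CU$ and $2U\|\eta\|_1\le\varepsilon$. The quantity $|\xi|+z$ is uniformly equivalent to $\|w\|$. Write $\beta=(\beta_1,\beta_2,\beta_3)$.

**Proposition 6.** For every $n<\infty$,
$$
\Big\|\sup_{[0,1]}U\Big\|_{L^n(\mathbb P)}\le C_n,\qquad\Big\|\int_0^1\varepsilon_t\,dt\Big\|_{L^n(\mathbb P)}\le C_n\delta. \tag{4.5}
$$
Moreover,
$$
dX=\big(F(X)-2X+O(\varepsilon)\big)\,dt+R\,d\beta, \tag{4.6}
$$
and, for almost every time,
$$
|\xi'-(F'(X)-2)\xi|\le C\varepsilon|\xi|+CUz,\qquad z'\le-z+C\varepsilon(|\xi|+z). \tag{4.7}
$$

*Proof.* We have $\sum_k\sigma_k^2\le CR^2\delta^{-2}$ and $\sum_{k\ge4}\sigma_k^2\le C\delta^2$. Itô's formula for powers of $\|\omega\|^2$ gives the first bound in (4.5).

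*Low modes.* By (2.1) and Lemma 5(b),
$$
|\langle e_j,B(f)f'\rangle|\le C\delta\|f\|\|f'\|\qquad(j\le3). \tag{4.8}
$$
By (4.1) and Lemma 5(a,b),
$$\delta N(\delta^{-1}e(X))=e(F(X))+O(\delta|X|^2),\qquad B(\delta^{-1}e(X))e(\xi)=e(F'(X)\xi)+O(\delta|X||\xi|).$$
By (4.8), the terms containing $\eta$ contribute $O(\delta U\|\eta\|)$ to the drift of $X$. The terms containing $\eta$ or $\zeta$ contribute $O(\delta\|\eta\||\xi|+Uz)$ to $\xi'$. This proves (4.6) and the first part of (4.7). It also shows that the drift of $X$ is $O(U^2)$.

*High modes of the solution.* For functions $f,\phi$ with $f$ of mean zero,
$$
\langle Kf,\{f,\phi\}\rangle=-2\langle\phi,N(f)\rangle=-\int S_\phi(\nabla A^{-1}f,\nabla A^{-1}f). \tag{4.9}
$$
Put $y=\eta-\delta K^{-1}GX$ and $\phi=e(DX)+\delta GX$. Then $K\omega=\phi+Ky$ and $S_\phi=O(\delta|X|)$. By (4.1),
$$2N(\omega)=\{\omega,Ky\}+\{e(X),\delta^{-1}\phi\}+\delta\{K^{-1}GX,\phi\}+\{y,\phi\}.$$
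Pair this identity with $Ky$.

- The first term, which is the fast transport, gives zero.
- The second gives $O(\delta U^2\|y\|)$ by Lemma 5(c). The third obeys the same bound.
- The fourth gives $O(\delta U\|y\|^2)$ by (4.9).

The remaining drift of $y$ is $-Ay+O(\delta U^2)$. The covariance of its noise has trace $O(\delta^2)$. Since $\|y\|\le CU/\delta$, Young's inequality gives
$$C\delta U\|y\|^2\le\tfrac14\|y\|^2+C(\delta U)^4\|y\|^2\le\tfrac14\|y\|^2+C\delta^2U^6 .$$
So $E=\langle Ky,y\rangle$ satisfies
$$dE+\tfrac12\|y\|_1^2\,dt\le C\delta^2U^6\,dt+d\mathcal M,\qquad d\langle\mathcal M\rangle\le C\delta^2E\,dt,$$
with $\mathcal M$ a martingale. Itô's formula for $E^n$ and stationarity give $\mathbb EE^n\le C_n\delta^{2n}$. Integrating over $[0,1]$ and applying the Burkholder–Davis–Gundy inequality, we get
$$\Big\|\int_0^1\|y\|_1^2\,dt\Big\|_{L^n(\mathbb P)}\le C_n\delta^2 .$$
Since $\|\eta-y\|_1\le C\delta U$, this proves (4.5).

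*High modes of the linearisation.* By (4.1),
$$
\begin{aligned}
2B(\omega)w={}&\{\omega,K\zeta\}+\big[\{e(X),e(D\xi)\}+\{e(\xi),e(DX)\}\big]\\
&+\big[\delta\{\eta,e(D\xi)\}+\{e(\xi),K\eta\}\big]+\{\zeta,e(DX)\}+\{\zeta,K\eta\}.
\end{aligned}
$$
Pair this with $K\zeta$. By Lemma 5(b) and (4.9), the five groups contribute, in order,
$$0,\qquad O(\delta U|\xi|z),\qquad O(\|\eta\|_1|\xi|z),\qquad O(\delta Uz^2),\qquad O(\|\eta\|_1\|\zeta\|_1z).$$
For the last group we used $\|N(\zeta)\|_{-1}\le C\|\zeta\|\|\zeta\|_1$. This contribution is at most $\frac12\langle K\zeta,A\zeta\rangle+C\|\eta\|_1^2z^2$. Since $\langle K\zeta,A\zeta\rangle\ge4z^2$, the second part of (4.7) follows. ∎

## 5. The stochastic Euler top

The limit system is
$$
d\bar X=(F(\bar X)-2\bar X)\,dt+R\,d\beta,\qquad\bar\xi'=(F'(\bar X)-2)\bar\xi. \tag{5.1}
$$
Here $F(x)=(d_1x_2x_3,\,d_2x_3x_1,\,d_3x_1x_2)$. Every $d_j$ is nonzero because the $m_j$ are distinct. Also $\operatorname{div}F=0$ and $x\cdot F(x)=0$. Hence the centred Gaussian with covariance $R^2I/4$ is stationary. Let $\bar\lambda(R)$ be the top Lyapunov exponent of (5.1).

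We use the following published result.

**Theorem** ([1, Theorem C]). Let $F$ be a nonzero homogeneous quadratic vector field on $\mathbb R^n$ with $\operatorname{div}F=0$ and $x\cdot F(x)=0$. Let $\mathsf A$ be symmetric and negative definite, and let the $\mathsf X_k$ be constant vectors. Consider
$$dx=(F(x)+\epsilon\mathsf Ax)\,dt+\sum_k\mathsf X_k\,d\beta_k$$
and its lift $(x,v)$ to $\mathbb R^n\times S^{n-1}$, where $v$ is the normalised tangent vector. Suppose that the lift satisfies the parabolic Hörmander condition uniformly in $\epsilon\in(0,1)$ on bounded sets. Suppose also that it has a unique stationary density for each $\epsilon$. Then the top exponent satisfies $\lambda^\epsilon/\epsilon\to\infty$ as $\epsilon\to0$.

**Lemma 7.** For each $\Lambda>0$ there is $R_0>0$ with the following property. For each $R_1>R_0$ there is an integer $\tau_0\ge1$ such that
$$
\mathbb E\big[\log|\bar\xi_{\tau_0}|-|\bar X_{\tau_0}|^2+|\bar X_0|^2\big]\ge\Lambda\tau_0 \tag{5.2}
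$$
for all $R\in[R_0,R_1]$ and all deterministic initial data with $|\bar\xi_0|=1$.

*Proof.* Put $\epsilon=R^{-2/3}$. The process $x_t=\epsilon\bar X_{\epsilon t}$ solves the equation in the cited theorem, with $\mathsf A=-2I$ and the coordinate vectors as $\mathsf X_k$. Its exponent is $\epsilon\bar\lambda(R)$. We check the two hypotheses.

Let $E_{ij}$ be the matrix units. The constant matrices $F_k=\partial_kF'$ are
$$F_1=d_2E_{23}+d_3E_{32},\qquad F_2=d_1E_{13}+d_3E_{31},\qquad F_3=d_1E_{12}+d_2E_{21}.$$
We have $[F_1,F_2]=d_3(d_2E_{21}-d_1E_{12})$. Together with $F_3$, this spans $E_{12}$ and $E_{21}$. By symmetry, the $F_k$ generate $\mathfrak{sl}_3(\mathbb R)$.

Modulo the noise directions, the bracket of $\partial_{x_k}$ with the lifted drift is the field $F_kv-(v\cdot F_kv)v$ on $S^2$. This field is independent of $x$ and $\epsilon$. Since $SL_3(\mathbb R)$ acts transitively on $S^2$, the uniform Hörmander condition holds.

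Every continuous path with the given starting point lies in the support of $x$. A short, large excursion along the $k$th axis makes the tangent map arbitrarily close to $\exp(tF_k)$, for any prescribed real $t$. These matrices generate $SL_3(\mathbb R)$. So the lift reaches every open set with positive probability.

Every stationary measure of the lift therefore has full support, and it has a smooth density by Hörmander's theorem. Two such measures cannot be mutually singular, so there is at most one. One exists because $S^2$ is compact.

The cited theorem now gives $\bar\lambda(R)\to\infty$. Choose $R_0>1$ so that $\bar\lambda(R)>\Lambda$ for all $R\ge R_0$.

Put $v=\bar\xi/|\bar\xi|$. By Itô's formula, the left side of (5.2) equals $\mathbb E\int_0^{\tau_0}q_R(\bar X_t,v_t)\,dt$, where
$$q_R(x,v)=v\cdot(F'(x)-2)v+4|x|^2-3R^2 .$$
This function tends to $+\infty$ as $|x|\to\infty$. Let $\pi_R$ be the unique stationary law of $(\bar X,v)$. The last two terms of $q_R$ have total mean zero under $\pi_R$. The Furstenberg–Khasminskii formula [15, Ch. 6] thus gives $\int q_R\,d\pi_R=\bar\lambda(R)$.

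Suppose that (5.2) fails for every integer $\tau_0=n$, with parameter $R^{(n)}\in[R_0,R_1]$ and some initial datum. The mean occupation measures $\pi^{(n)}$ over $[0,n]$ satisfy $\int q_{R^{(n)}}\,d\pi^{(n)}<\Lambda$, so they are tight. Pass to a subsequence along which $R^{(n)}\to R$ and $\pi^{(n)}$ converges.

The transition kernels are jointly weakly continuous in $R$ and the initial state. Hence the limit is stationary and equals $\pi_R$. Lower semicontinuity gives $\bar\lambda(R)\le\Lambda$, a contradiction. ∎

## 6. Proof of Theorem A

Recall that the exponent of (1.1) is $\nu$ times that of (1.3).

### Part 2

Take $R\le1$. By (4.8),
$$|\xi|'\le-|\xi|+C\delta\|\omega\|(|\xi|+z).$$
Add the second inequality of (4.7) and apply the ergodic theorem:
$$\lambda\le-1+C\,\mathbb E(\delta\|\omega_0\|+\varepsilon_0)\le-1+C(R+\delta).$$
Here we used (4.5) and the balance $2\mathbb E\|\omega_0\|_1^2=\sum\sigma_k^2\le CR^2\delta^{-2}$. The right side is at most $-1/2$ for small $R$ and $\delta$.

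### Part 1

Fix $\Lambda,R_0,R_1,\tau_0$ as in Lemma 7. We show that $\liminf_{\delta\to0}\lambda\ge\Lambda$, uniformly over $R\in[R_0,R_1]$ and over noises satisfying (1.2). This suffices, because $\Lambda$ is arbitrary.

By (1.2) and Lemma 5(d), condition (1.4) holds with $L=\delta^{-n_0}$ for small $\delta$. Fix $\gamma\ge1$. Let $T$ be the least multiple of $\tau_0$ exceeding $\gamma\log(1/\delta)$. Then
$$\exp(CT^{3/4})=\delta^{-o(1)}\qquad\text{as }\delta\to0 .$$

*Step 1: growth with high probability.* Take $w_0=e(\xi_0)$ with $|\xi_0|=1$. On the block $[k\tau_0,(k+1)\tau_0]$, let $(\bar X^k,\bar\xi^k)$ solve (5.1) with the same Brownian motion $\beta$, starting from $(X_{k\tau_0},\xi_{k\tau_0}/|\xi_{k\tau_0}|)$. If $\xi_{k\tau_0}=0$, use a fixed unit vector. Put
$$\Delta_k=\log|\bar\xi^k_{(k+1)\tau_0}|-|\bar X^k_{(k+1)\tau_0}|^2+|X_{k\tau_0}|^2 .$$
By (5.2), the conditional mean of $\Delta_k$ given the past at time $k\tau_0$ is at least $\Lambda\tau_0$. By (4.5) and the energy identity for (5.1), every moment of $\Delta_k$ and of $\sup|\bar X^k|$ is bounded uniformly in $k$ and $\delta$.

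Let $\Omega_\delta$ be the event on which
$$\sup_{[0,T]}U\le T^{1/4},\qquad\max_{k<T/\tau_0}\sup|\bar X^k|\le T^{1/4},\qquad\int_0^T\varepsilon\le\delta^{3/4},$$
and
$$\sum_{j\le k<l}\Delta_k\ge\Lambda\tau_0(l-j)-T^{3/4}\qquad\text{for all }0\le j\le l\le T/\tau_0 .$$
Markov's inequality, (4.5) and Burkholder's maximal inequality give
$$
\mathbb P(\Omega_\delta^c)=O(T^{-n})\qquad\text{for every }n. \tag{6.1}
$$

Work on $\Omega_\delta$. Let $t_*$ be the first time at which $z=\delta^{1/2}|\xi|$, capped at $T$. On $[0,t_*]$, (4.7) gives
$$|\xi'-(F'(X)-2)\xi|\le C(\varepsilon+\delta^{1/2}T^{1/4})|\xi| .$$
In particular $\xi$ does not vanish there. On each block contained in $[0,t_*]$, Gronwall's inequality and (4.6) yield
$$|X-\bar X^k|\le\delta^{3/4-o(1)},\qquad\Big|\frac{\xi}{|\xi_{k\tau_0}|}-\bar\xi^k\Big|\le\delta^{1/2-o(1)},\qquad|\bar\xi^k|\ge\delta^{o(1)}.$$
So the increment of $\log|\xi|-|X|^2$ over such a block is $\Delta_k+O(\delta^{1/3})$.

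Over part of a block, $\log|\xi|$ changes by at most $CT^{1/4}$. Also $|X|^2\le CT^{1/2}$ throughout. Summing over blocks, we obtain for small $\delta$
$$
\log|\xi_t|-\log|\xi_r|\ge\Lambda(t-r)-2T^{3/4}\qquad(0\le r\le t\le t_*). \tag{6.2}
$$
Since $z_0=0$, (4.7) and (6.2) imply that, for $t\le t_*$,
$$z_t\le C\delta^{3/4}\sup_{r\le t}|\xi_r|\le C\delta^{3/4}e^{2T^{3/4}}|\xi_t|<\delta^{1/2}|\xi_t| .$$
Hence $t_*=T$, and
$$
\ell(0,T)\ge\Lambda T-2T^{3/4}\qquad\text{on }\Omega_\delta. \tag{6.3}
$$

*Step 2: the exceptional event.* With $C'$ large, put
$$\Theta=C'\Big(T\sup_{[0,T]}U+\int_0^T\varepsilon+\mathbf 1_{\{\int_0^T\varepsilon>1\}}\sup_{[0,T]}\varepsilon\Big).$$
We check the hypotheses of Lemma 4. By (4.7), $|\xi|+z$ grows over $[r,t]$ by a factor of at most $\exp(C\int_r^t(U+\varepsilon))$. Thus $\ell(r,t)\le\Theta$.

If $t-r\le1/\Theta$, then $\int_r^t\varepsilon\le1$ and $\int_r^tU\le1/C'$. By (4.8), $|\xi'|\le CU(|\xi|+z)$. Starting from $w_r=e_1$, we get $|\xi_t-\xi_r|\le|\xi_r|/2$. Hence $\|J_{r,t}\|\ge1/2$.

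By (4.5), $\mathbb P(\int_0^T\varepsilon>1)=O(\delta^n)$ for every $n$. By (2.4), each moment of $\sup_{[0,T]}\varepsilon$ is at most a power of $1/\delta$. Together with (4.5), this gives $\|\Theta\|_{L^n(\mathbb P)}=O(T^2)$ for every $n$. Since $\log L\le n_0T$, Lemma 4 gives
$$\|\ell(0,T)^-\|_{L^2(\mathbb P)}=O(T^C).$$
By (6.1), (6.3) and the Cauchy–Schwarz inequality,
$$\mathbb E\,\ell(0,T)\ge(\Lambda-o(1))\,T .$$

*Step 3: conclusion.* For $T\ge1$ we have $\lambda T+\lambda^-\le\lambda^+T$. Theorem B therefore gives
$$\lambda^+\ge\frac{\mathbb E\,\ell(0,T)-C\log L}{T}\ge\Lambda-o(1)-\frac{Cn_0}{\gamma},$$
where $C$ does not depend on $\gamma$. Let $\delta\to0$ and then $\gamma\to\infty$. Since $\Lambda>0$, we obtain $\liminf_{\delta\to0}\lambda\ge\Lambda$. ∎
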